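\documentclass{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Sha}{Sha}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ad}{\mathbf{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{conj}{Conjecture}

\begin{document}

\title[The Mordell--Weil sieve for complete intersections]
{The Mordell--Weil Sieve for almost all Complete Intersections
in three families of Abelian Varieties}
\author{Claude}
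\date{Autonomous unpublished manuscript}

\begin{abstract}
Scharaschkin and Poonen have predicted that the absence of rational
points on a curve in an abelian variety $A$ can always be detected by
reducing the Mordell--Weil group of $A$ modulo finitely many primes.
We prove this for $100\%$ of the complete intersection curves of any
given multidegree in $A$, with no hypothesis on the rank, in three
situations. The first is when $A$ has two elliptic isogeny factors over
the algebraic closure. The second is when $A$ is the Jacobian of
$y^n=f(x)$ over $\Q$, with $n$ an odd prime and $\deg f$ even and prime
to $n$. The third is on average over the Jacobians of the curves
$y^2=f(x)$ with $f$ quintic. For products of elliptic curves we find the
exact exponent of the number of exceptions, in every codimension. If the
Shafarevich--Tate group of $A$ is finite, the obstruction we find is a
Brauer--Manin obstruction.
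\end{abstract}

\maketitle

\section{Introduction}

\subsection{Historical background}
Let $Z$ be a closed subvariety of an abelian variety $A$ over a number
field $K$. Suppose that for some finite set $\Pi$ of primes no point of
$A(K)$ reduces into $Z(\F_\fp)$ simultaneously for all $\fp\in\Pi$. Then
$Z(K)$ is empty. This test, known as the \textbf{Mordell--Weil sieve},
is due to Scharaschkin \cite{Sch}, who related it to the Brauer--Manin
obstruction. Whether the latter is the only obstruction to the Hasse
principle for curves is a central open question. Granted the finiteness
of Shafarevich--Tate groups, a positive answer would follow from the
next conjecture.

\begin{conj}[Poonen {\cite[Conjecture 5.1]{Poonen}}]\label{conj:P}
Let $C/K$ be a curve of genus at least $2$, embedded in its Jacobian $J$
by a $K$-rational divisor class of degree $1$. If $C(K)=\emptyset$, then
for some finite set $\Pi$ of primes of good reduction for $C$ the images
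of $J(K)$ and $\prod_{\fp\in\Pi}C(\F_\fp)$ in
$\prod_{\fp\in\Pi}J(\F_\fp)$ are disjoint.
\end{conj}

Poonen expects the same for subvarieties of any dimension
\cite[Question 7.4]{Poonen}. There is extensive numerical evidence in
genus $2$, due to Flynn \cite{Flynn} and to Bruin and Stoll \cite{BS}.
Over global function fields much of the analogous picture has been
established by Poonen and Voloch \cite{PV}. Less is known over number
fields. Stoll \cite{Stoll} shows that the Brauer--Manin obstruction
suffices for curves with a non-constant map to an abelian variety having
finite Mordell--Weil and Shafarevich--Tate groups. Bhargava \cite{Bh}
uses $2$-descent to obstruct a proportion of hyperelliptic curves that
tends to $1$ with the genus. For Mordell--Weil groups of arbitrary rank,
the main theoretical support for Conjecture~\ref{conj:P} is a heuristic
argument of Poonen \cite[Theorem 7.2]{Poonen}, later refined by Creutz,
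Viray and Voloch \cite{CVV}.

\subsection{Our results}
Let $d=[K:\Q]$, and let $A\subset\PP^N_K$ be an abelian variety of
dimension $g\ge2$. Fix $1\le c\le g-1$ and positive integers
$e_1,\dots,e_c$, and put $k=g-c$. Let $\Lambda$ be the $\OO_K$-module of
tuples $F=(F_1,\dots,F_c)$, where $F_i\in\OO_K[x_0,\dots,x_N]$ is a form
of degree $e_i$. Let $\Lambda(X)$ be the set of those $F$ whose
coefficients have absolute value at most $X$ in every complex embedding.
We study the varieties
\[
Z_F=A\cap\{F_1=\dots=F_c=0\}.
\]
For $F$ outside a proper Zariski closed set, $Z_F$ is smooth and
geometrically integral of dimension $k$, with ample canonical bundle.
When $c=1$ and $e_1$ is even we also consider the double cover
\[
W_F\;:\; y^2=F(x), \qquad x\in A.
\]

Call a prime $\fp\nmid 2$ of $K$ \textbf{good} if the closure of $A$ in
$\PP^N$ over the local ring at $\fp$ is an abelian scheme. Let $\Pi$ be a
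finite set of good primes. We say that $Z_F$ \textbf{survives $\Pi$} if
there is some $P\in A(K)$ such that $F_1,\dots,F_c$ vanish at the
reduction of $P$ modulo every $\fp\in\Pi$. We say that $W_F$ survives
$\Pi$ if there is some $P\in A(K)$ such that the value of $F$ at the
reduction of $P$ is a square (possibly zero) in $\F_\fp$ for every
$\fp\in\Pi$. A variety that survives every $\Pi$ is a \textbf{survivor}.
Any $Z_F$ or $W_F$ with a rational point is a survivor. Write
\[
\sigma(X)=\frac{\#\{F\in\Lambda(X) : \text{$Z_F$ is a survivor}\}}
{\#\Lambda(X)},
\]
and let $\tau(X)$ be the corresponding proportion for the $W_F$.

\begin{thm}\label{thm:ell}
Suppose that over $\overline{K}$ the abelian variety $A$ has an isogeny
factor which is a product of $h$ elliptic curves, and that $k<h$. Then
for every $\eps>0$,
\[
\sigma(X)\ll X^{-d(h-k)+\eps}.
\]
If $A$ is geometrically isogenous to a product of elliptic curves, then
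\[
X^{-dc}\ll\sigma(X)\ll X^{-dc+\eps}.
\]
\end{thm}

Our second theorem applies to absolutely simple abelian varieties of
arbitrarily large dimension.

\begin{thm}\label{thm:super}
Let $K=\Q$. Let $n=2h+1$ be an odd prime, and let $f\in\Q[x]$ be
squarefree, of positive even degree prime to $n$. Let $B$ be the
Jacobian of the curve $y^n=f(x)$, and suppose that $B$ is an isogeny
factor of $A$ over $\Q$.
\begin{enumerate}
\item[(i)] If $k<h$, then $\sigma(X)\ll X^{-(h-k)+\eps}$ for every
$\eps>0$.
\item[(ii)] If $k=h$, then $\sigma(X)\ll X^{-\gamma/\log\log X}$ for
every $\gamma>0$.
\item[(iii)] If $\deg f=2$ and $A=B$, then
$\tau(X)\ll X^{-\gamma/\log\log X}$ for every $\gamma<\log 2$.
\end{enumerate}
In particular, $\sigma(X)\to0$ whenever the $Z_F$ are curves.
\end{thm}

To reach abelian varieties with no extra endomorphisms we let $A$ vary
too. Let $\cF(H)$ be the set of polynomials
\[
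f=x^5+a_2x^3+a_3x^2+a_4x+a_5, \qquad a_i\in\Z,\qquad |a_i|\le H^i,
\]
with discriminant $\Delta(f)\ne0$, for which no prime $p$ satisfies
$p^{2i}\mid a_i$ for all $i$. Let $J_f$ be the Jacobian of $y^2=f(x)$.
This extends to an abelian scheme over $\Z[1/2\Delta(f)]$, which we embed
in $\PP^{15}$ by any basis, over that ring, of the sections of four times
the theta divisor. For a form $F$ of degree $e_1$ in $16$ variables we
obtain $Z_{f,F}\subset J_f$ and, if $e_1$ is even, a double cover
$W_{f,F}$ of $J_f$.

\begin{thm}\label{thm:two}
Let $\eps>0$ and $T=\min\{H,X\}\ge 2$. The proportion of pairs
$(f,F)\in\cF(H)\times\Lambda(X)$ for which $Z_{f,F}$ is a survivor is
\[
\ll\exp\bigl(-(\log T)^{1/2-\eps}\bigr).
\]
If $e_1$ is even, the same bound holds for the surfaces $W_{f,F}$. The
implied constants depend only on $e_1$ and $\eps$.
\end{thm}

These three theorems are unconditional. The first two have the following
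consequences, in which proportions refer to $\Lambda(X)$ as
$X\to\infty$.

\begin{thm}\label{thm:BM}
Let $A$ and $k$ be as in Theorem~\ref{thm:ell}, or as in part (i) or
(ii) of Theorem~\ref{thm:super}.
\begin{enumerate}
\item[(i)] If $k=1$, then Conjecture~\ref{conj:P} holds for $100\%$ of
the curves $Z_F$.
\item[(ii)] If $\Sha(A/K)$ is finite, then $Z_F(\Ad_K)^{\Br}=\emptyset$
for $100\%$ of $F$.
\item[(iii)] If all $e_i\ge3$, then a positive lower proportion of the
$Z_F$ have points everywhere locally. Consequently $100\%$ of these
violate the Hasse principle, and if $\Sha(A/K)$ is finite then $100\%$
of the violations are explained by the Brauer--Manin obstruction.
\end{enumerate}
\end{thm}

Some remarks are in order.
\begin{itemize}
\item Nothing is assumed about the rank of $A(K)$. The obstruction is
always found at primes of norm $O(\log X)$.
\item Only the Shafarevich--Tate group of the fixed variety $A$ enters
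Theorem~\ref{thm:BM}, and not that of the Jacobian of the varying curve.
For example, all of Theorem~\ref{thm:BM} is unconditional if $A$ is a
product of elliptic curves over $\Q$ of analytic rank $1$, by the
theorems of Gross--Zagier and Kolyvagin.
\item If $\deg f\ge6$ and the Galois group of $f$ is the full symmetric
group, then the Jacobian $B$ in Theorem~\ref{thm:super} has geometric
endomorphism ring $\Z[\zeta_n]$ \cite{Z04}, so it is absolutely simple.
In Theorem~\ref{thm:two}, $100\%$ of the $f$ have Galois group $S_5$, and
then $J_f$ has geometric endomorphism ring $\Z$ \cite{Z00}.
\item We do not prove Conjecture~\ref{conj:P} in general. Our results
concern almost all members of a family, and we are unable to treat an
arbitrary fixed $A$.
\item A proof of Vojta's conjecture has recently been announced
\cite{OAI}. We make no use of it. It constrains rational points, whereas
a survivor need only come from a point of the profinite completion of
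$A(K)$, and we know of no way to deduce our bounds from it.
\end{itemize}

\subsection{Limitations of the heuristic argument}
Poonen's argument runs as follows. Suppose there are many primes $\fp$
for which $\#A(\F_\fp)$ has only small prime factors. These orders then
have a small common multiple $D$. If $A(K)$ has $r$ generators, its image
in $\prod A(\F_\fp)$ has at most $D^r$ elements, and so is unlikely to
meet a product of small random subsets of the $A(\F_\fp)$.

Two assumptions are made here. The first is that the sets $Z(\F_\fp)$ are
random. For the family $Z_F$ the Chinese Remainder Theorem supplies as
much randomness as is needed. The second is the smoothness of the group
orders \cite[Conjecture 7.1]{Poonen}, and this is the serious one. The
Chebotarev Density Theorem gives information only about very small
divisors of $\#A(\F_\fp)$, and the assumption is open even for a single
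elliptic curve without complex multiplication.

For the multiplicative group this difficulty is absent, as moduli
with many prime factors and small period are readily available. Counting
the residues of an exponential family modulo such numbers is used by
\'Ad\'am, Hajdu and Luca \cite{AHL} for sums of $S$-units, and by Freitas
and Siksek \cite[Section 7]{FS}, with Mersenne numbers as moduli, for a
density problem concerning quadratic fields. We use the same counting
principle.

\subsection{Our approach}
We prove a form of Poonen's bound (Lemma~\ref{lem:sieve}) in which $D$
need not kill the groups $A(\F_\fp)$. Each prime $\fp$ saves a factor
$(\Nm\fp)^{c}$, and loses the part of $\#A(\F_\fp)$ that does not divide
$D$. This leaves room for much weaker information than smoothness.

For Theorem~\ref{thm:ell} it is enough that the order of an elliptic
curve modulo $\fp$ usually has a prime factor in a fixed interval
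$[M,M']$. Indeed the primes of norm up to $x$ save a factor exponential
in $x$, while $\log D$ is only $O(x/M)$.

For Theorem~\ref{thm:super} we do not attempt to factor $\#A(\F_p)$
completely. A parity argument shows that it is divisible by $(p+1)^h$
when $p\equiv-1\pmod n$. If $k=h$, this makes the saving and the loss
exactly balance, and one further bounded divisor, provided by the
Chebotarev Density Theorem, decides the matter.

For Theorem~\ref{thm:two} we obtain smooth orders on average from the
work of Lenstra, Pila and Pomerance on factoring integers with genus $2$
curves, and we control $r$ by a theorem of Bhargava and Gross.

\subsection{Notational conventions}
The letters $p$, $\ell$, $m$ denote rational primes, and $\Nm$ is the
absolute norm. Densities of sets of primes are natural densities. For
$y\ge1$ we write $\cL(y)$ for the least common multiple of the positive
integers up to $y$. By Chebyshev's estimate,
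\begin{equation}\label{eqn:cheb}
\log\cL(y)\le 2y.
\end{equation}
We let $t$ be the rank of the free $\OO_K$-module $\Lambda$. Except in
Sections~\ref{sec:sieve} and~\ref{sec:two}, implied constants may depend
on $K$, on $A\subset\PP^N$, on the $e_i$, and on $\eps$ or $\gamma$.

\section{Theoretical Background}
Here we state the results from the literature on which the proofs rest.

\subsection{Galois images of elliptic curves}

\begin{thm}[Serre {\cite[Sections 4.4 and 4.5]{Serre}}]\label{thm:serre}
Let $E$ be an elliptic curve over a number field $L$ over which all its
endomorphisms are defined. The image of $\Gal(\overline{L}/L)$ acting on
the torsion of $E$ is open in $\GL_2(\widehat{\Z})$ if $\End E=\Z$, and is
open in $(\End E\otimes\widehat{\Z})^\times$ otherwise.
\end{thm}

\subsection{Jacobians of genus 2 curves}
We need only the following weak form of the main result of \cite{LPP} for
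quintic polynomials.

\begin{thm}[Lenstra, Pila and Pomerance]\label{thm:LPP}
There is an absolute constant $0<\kappa\le1$ with the following property.
Let $p$ be a sufficiently large prime, and let $S$ be a set of at least
$p$ odd integers in the interval
$[p^2-\kappa p^{3/2},\,p^2+\kappa p^{3/2}]$. Then there are at least
$\#S\cdot p^{9/2}/(\log p)^3$ squarefree quintic polynomials
$f\in\F_p[x]$ for which the number of $\F_p$-points on the Jacobian of
$y^2=f(x)$ belongs to $S$.
\end{thm}

\begin{thm}[Bhargava and Gross \cite{BG}]\label{thm:BG}
The average order of the $2$-Selmer group of $J_f$ over $f\in\cF(H)$
tends to $3$ as $H\to\infty$. In particular,
\[
\sum_{f\in\cF(H)}2^{\rank J_f(\Q)}\ll\#\cF(H).
\]
\end{thm}

\subsection{The Brauer--Manin set of an abelian variety}
The next result is a standard consequence of global duality; see
\cite{Wang}, \cite{Sch} or \cite{Stoll}.

\begin{thm}\label{thm:dual}
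If $\Sha(A/K)$ is finite, then the image of $A(\Ad_K)^{\Br}$ in
$\prod_{\fp}A(K_\fp)$, the product being over the finite primes, is the
closure of $A(K)$.
\end{thm}

\subsection{Local solubility in families}

\begin{thm}[Benoist {\cite[Th\'eor\`eme 1.5(i)]{Benoist}}]\label{thm:ben}
Let $Y\subset\PP^N$ be a geometrically integral Cohen--Macaulay
subvariety of dimension $s\ge2$, and let $e\ge2$. The hypersurfaces of
degree $e$ whose intersection with $Y$ is not geometrically integral of
dimension $s-1$ form a closed set of codimension at least
$\binom{e+s-1}{e}-s$.
\end{thm}

An open subset $\Theta$ of a real vector space is a \textbf{semi-cone} if
$X\Theta\subseteq\Theta$ for all $X\ge1$. The following is a special case
of \cite[Theorem 1.4]{BBL}.

\begin{thm}[Bright, Browning and Loughran]\label{thm:BBL}
Let $Y/K$ be a smooth variety with $Y(\Ad_K)\ne\emptyset$, and let
$\pi:Y\to\mathbb{A}^t$ be a projective morphism whose fibres over all
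points of codimension at most $1$ are geometrically integral. Let
$\Psi\subset(K\otimes\mathbb{R})^t$ be a bounded set of positive measure,
with boundary of measure zero, lying in a semi-cone contained in
$\pi(Y(K\otimes\mathbb{R}))$. Then the proportion of points of
$\OO_K^t\cap X\Psi$ whose fibre is everywhere locally soluble tends to a
positive limit as $X\to\infty$.
\end{thm}

\section{The Sieve Inequality}\label{sec:sieve}
For a good prime $\fp$ put
\[
\theta_\fp=
\begin{cases}
(\Nm\fp)^{-c} & \text{when considering the $Z_F$},\\[2pt]
(\Nm\fp+1)/(2\Nm\fp) & \text{when considering the $W_F$}.
\end{cases}
\]

\begin{lem}\label{lem:sieve}
Suppose $A(K)$ is generated by $r$ elements. Let $D$ be a positive
integer, and let $\Pi$ be a finite set of good primes whose product $\ga$
satisfies $\Nm\ga\le X^d$. Then the proportion of $F\in\Lambda(X)$ for
which $Z_F$ (respectively $W_F$) survives $\Pi$ is
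\[
\ll D^r\prod_{\fp\in\Pi}
\frac{\theta_\fp\cdot\#A(\F_\fp)}{\gcd(D,\#A(\F_\fp))}.
\]
The implied constant depends only on $K$ and $t$.
\end{lem}
\begin{proof}
A finite abelian group $G$ has a subgroup of order $\gcd(D,\#G)$, and
this subgroup is killed by $D$. Hence $\#(DG)\le\#G/\gcd(D,\#G)$. Let $I$
be the image of $A(K)$ in $\prod_{\fp\in\Pi}A(\F_\fp)$. Then
\begin{equation}\label{eqn:image}
\#I=\#(I/DI)\cdot\#(DI)\le
D^r\prod_{\fp\in\Pi}\frac{\#A(\F_\fp)}{\gcd(D,\#A(\F_\fp))}.
\end{equation}

Fix $(P_\fp)\in I$ and choose homogeneous coordinates for each $P_\fp$.
Evaluation at $P_\fp$ is a surjective linear map
$\Lambda/\fp\Lambda\to\F_\fp^c$. The condition imposed on $F$ at $P_\fp$
in the definition of survival is therefore met by a proportion
$\theta_\fp$ of $\Lambda/\fp\Lambda$. By the Chinese Remainder Theorem,
the $F$ which survive $\Pi$ lie in at most
\begin{equation}\label{eqn:classes}
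\#I\cdot(\Nm\ga)^t\prod_{\fp\in\Pi}\theta_\fp
\end{equation}
cosets of $\ga\Lambda$.

A non-zero element of $\ga$ has absolute value at least $(\Nm\ga)^{1/d}$
in some complex embedding. As $(\Nm\ga)^{1/d}\le X$, a comparison of
volumes shows that each coset of $\ga\Lambda$ contains
$O\bigl((X^d/\Nm\ga)^t\bigr)$ elements of $\Lambda(X)$. Since
$\#\Lambda(X)\gg X^{dt}$, the lemma follows from \eqref{eqn:image} and
\eqref{eqn:classes}.
\end{proof}

We shall want $\Nm\ga$ to be nearly as large as Lemma~\ref{lem:sieve}
permits.

\begin{lem}\label{lem:choose}
Fix $\rho>0$ and put $x=\rho^{-1}d\log X$. Let $\Sigma$ be a set of primes
with norms in $(x/2,x]$ such that
$\sum_{\fp\in\Sigma}\log\Nm\fp\ge\rho x$. Then there is a subset
$\Pi\subseteq\Sigma$ whose product $\ga$ satisfies
\[
X^d/x<\Nm\ga\le X^d,\qquad\text{and}\qquad
\#\Pi\sim\frac{d\log X}{\log\log X}\quad\text{as $X\to\infty$}.
\]
\end{lem}
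\begin{proof}
The product of all the norms is at least $X^d$. Take $\Pi$ maximal
subject to $\Nm\ga\le X^d$. This gives the first assertion. The second
follows because $\log\Nm\fp\sim\log\log X$ uniformly for $\fp\in\Sigma$.
\end{proof}

\section{Proof of Theorem~\ref{thm:ell}}\label{sec:ell}
We start with a standard application of Theorem~\ref{thm:serre}.

\begin{lem}\label{lem:factor}
Let $E/L$ be as in Theorem~\ref{thm:serre}, and let $M\ge2$ and $\eta>0$.
If $M'$ is sufficiently large, then the primes $\fP$ of $L$ for which
$\#E(\F_\fP)$ has no prime factor in $[M,M']$ have density less than
$\eta$.
\end{lem}
\begin{proof}
If $\End E=\Z$, let $\mathcal{P}$ be the set of all primes and let
$G_\ell=\GL_2(\F_\ell)$. Otherwise let $\mathcal{P}$ be the set of primes
that split in $\End E$, and let
$G_\ell=(\End E\otimes\F_\ell)^\times$, a split Cartan subgroup of
$\GL_2(\F_\ell)$. In both cases $\sum_{\ell\in\mathcal{P}}1/\ell$
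diverges. By Theorem~\ref{thm:serre}, after removing finitely many primes
from $\mathcal{P}$, the group $\Gal(\overline{L}/L)$ surjects onto every
finite product of distinct $G_\ell$ with $\ell\in\mathcal{P}$.

For $\fP\nmid\ell$ of good reduction, $\ell$ divides $\#E(\F_\fP)$
exactly when Frobenius at $\fP$ has the eigenvalue $1$ on $E[\ell]$. The
proportion of elements of $G_\ell$ with this eigenvalue is
$(\ell^2-2)/\bigl((\ell^2-1)(\ell-1)\bigr)$ in the first case, and at
least $1/(\ell-1)$ in the second. Both are at least $1/\ell$. By the
Chebotarev Density Theorem the density in question is at most
$\prod(1-1/\ell)$, the product being over
$\ell\in\mathcal{P}\cap[M,M']$. This tends to $0$ as $M'\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ell}]
Choose a finite extension $L/K$ over which $A$ is isogenous to
$E_1\times\dots\times E_h\times A'$, where the $E_i$ are elliptic curves
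with all their endomorphisms defined over $L$, and $\dim A'=g-h$. Let
$A(K)$ be generated by $r\ge1$ elements, and put
\[
\rho=\frac{1}{3[L:K]},\qquad x=\frac{d\log X}{\rho},\qquad
M=2+\frac{8hrd}{\rho\,\eps}.
\]
By Lemma~\ref{lem:factor} with $\eta=1/(4h)$, we can fix $M'$ so that the
primes $\fP$ of $L$ for which every $\#E_i(\F_\fP)$ has a prime factor in
$[M,M']$ have density at least $3/4$. This density exists by the
Chebotarev Density Theorem, and is unaffected if we keep only those $\fP$
which have degree one over $\Q$ and lie above good primes of $K$. Let
$\Sigma$ be the set of primes of $K$ with norm in $(x/2,x]$ lying below
such a $\fP$. For large $X$,
\[
\sum_{\fp\in\Sigma}\log\Nm\fp\ge\frac{(3/8+o(1))\,x}{[L:K]}\ge\rho x.
\]
Let $\Pi$ and $\ga$ be given by Lemma~\ref{lem:choose}, and put
\[
D=\bigl(\cL(M')\cdot\cL(2x/M)\bigr)^h.
\]

Let $\fp\in\Pi$, and let $\fP$ be a prime above it as in the definition
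of $\Sigma$, so that $\F_\fP=\F_\fp$. By the Hasse bound,
$\#E_i(\F_\fP)\le2x$ for large $X$. Thus $\#E_i(\F_\fP)$ is the product of
a prime at most $M'$ and an integer at most $2x/M$. It follows that
$\prod_i\#E_i(\F_\fP)$ divides $D$. Isogenous abelian varieties over a
finite field have the same number of points, so
\[
\frac{\#A(\F_\fp)}{\gcd(D,\#A(\F_\fp))}\le\#A'(\F_\fP)
\le4^g(\Nm\fp)^{g-h}.
\]
As $g-h-c=k-h$, Lemma~\ref{lem:sieve} gives
\[
\sigma(X)\ll D^r\cdot4^{g\cdot\#\Pi}\cdot(\Nm\ga)^{-(h-k)}.
\]
By \eqref{eqn:cheb} and the choice of $M$,
\[
D^r\le\exp(2hrM'+4hrx/M)\ll X^{\eps/2}.
\]
By Lemma~\ref{lem:choose}, $4^{g\cdot\#\Pi}=X^{o(1)}$ and
$\Nm\ga=X^{d-o(1)}$. This proves the first assertion.

If $h=g$ then $h-k=c$, which gives the upper bound in the second
assertion. The $F$ vanishing at the origin of $A$ form a submodule of
$\Lambda$ of rank $t-c$. There are $\gg X^{d(t-c)}$ of them in
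$\Lambda(X)$, and each gives a survivor. This proves the lower bound.
\end{proof}

\section{Proof of Theorem~\ref{thm:super}}\label{sec:super}
In this section $K=\Q$, and $n$, $h$, $f$, $B$ are as in
Theorem~\ref{thm:super}. For a prime $p$ of good reduction we write
$P_{A,p}\in\Z[U]$ for the characteristic polynomial of Frobenius, so that
$\#A(\F_p)=P_{A,p}(1)$.

\subsection{A large divisor of the group order}
For Picard curves, where $n=3$ and $\deg f=4$, the following
factorization is known; see \cite{AFP}.

\begin{lem}\label{lem:parity}
Let $p\equiv-1\pmod n$ be a prime of good reduction for $B$. Then
$(U^2+p)^h$ divides $P_{B,p}(U)$.
\end{lem}
\begin{proof}
Let $b=\deg f$. As $n\nmid b$, we have $2\dim B=(n-1)(b-1)$. Choose
$\ell\ne p$ and let $V=T_\ell B\otimes\overline{\Q}_\ell$. Let $\zeta$ be
the operator on $V$ induced by $(x,y)\mapsto(x,\zeta_ny)$. The quotient
of the curve by this automorphism has genus $0$, so $\zeta$ fixes no
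non-zero vector. Its characteristic polynomial has integer coefficients,
and is therefore the $(b-1)$-th power of the $n$-th cyclotomic
polynomial. Thus $V$ is the sum of $n-1$ eigenspaces $V_\omega$, indexed
by the primitive $n$-th roots of unity, and each has odd dimension $b-1$.

Let $\phi$ be a Frobenius element at $p$, and let $\psi$ be the
non-degenerate alternating form on $V$ given by the Weil pairing for the
canonical polarization. Then
\[
\phi\zeta\phi^{-1}=\zeta^p=\zeta^{-1},\qquad
\psi(\zeta u,\zeta v)=\psi(u,v),\qquad
\psi(\phi u,\phi v)=p\,\psi(u,v).
\]
The first relation gives $\phi V_\omega=V_{\omega^{-1}}$. The second
shows that $\psi$ puts $V_\omega$ and $V_{\omega^{-1}}$ in perfect
duality. Consider the alternating form on $V_\omega$ defined by
\[
\beta(u,v)=\psi(u,\phi v)-\psi(v,\phi u).
\]
Since $-\psi(v,\phi u)=\psi(\phi u,v)=p^{-1}\psi(\phi^2u,\phi v)$, we have
\[
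\beta(u,v)=\psi(u+p^{-1}\phi^2u,\;\phi v).
\]
As $\dim V_\omega$ is odd, the radical of $\beta$ contains some $u\ne0$.
The vector $u+p^{-1}\phi^2u$ of $V_\omega$ is then orthogonal to
$V_{\omega^{-1}}$, and so $\phi^2u=-pu$.

This holds for each $\omega$. Hence the roots $\pm\sqrt{-p}$ of $P_{B,p}$
have total multiplicity at least $n-1=2h$. The lemma follows as $U^2+p$
is irreducible over $\Q$.
\end{proof}

Fix an odd prime $m$. Let $\mathcal{P}_m$ be the set of good primes
$p\nmid mn$ whose Frobenius class in $\Gal(\Q(A[m],\zeta_{mn})/\Q)$ is
that of complex conjugation. This set has positive density, and its
elements are congruent to $-1$ modulo both $m$ and $n$.

\begin{lem}\label{lem:divisor}
Let $p\in\mathcal{P}_m$. Then $(p+1)^h$ divides $\#A(\F_p)$. If $g=h$ the
two are equal, and if $g>h$ then $m(p+1)^h$ divides $\#A(\F_p)$.
\end{lem}
\begin{proof}
Since $B$ is an isogeny factor of $A$, it has good reduction at $p$, and
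Lemma~\ref{lem:parity} gives $P_{A,p}(U)=(U^2+p)^hR(U)$ with $R\in\Z[U]$
monic of degree $2(g-h)$. Putting $U=1$ proves the first two assertions.
Complex conjugation interchanges the two summands of the Hodge
decomposition of $H^1(A(\mathbb{C}),\mathbb{C})$, so its characteristic
polynomial on $T_mA$ is $(U^2-1)^g$. Thus
$P_{A,p}\equiv(U^2-1)^g\pmod m$. As $p\equiv-1\pmod m$, we deduce that
$R\equiv(U^2-1)^{g-h}\pmod m$. If $g>h$ then $m\mid R(1)$.
\end{proof}

\subsection{Shifted primes}

\begin{lem}\label{lem:shift}
Let $y=x/(\log x)^2$. The number of primes $p\le x$ for which $p+1$ does
not divide $\cL(y)$ is $o(x/\log x)$.
\end{lem}
\begin{proof}
For such $p$ there is a prime power $\ell^j>y$ dividing $p+1$. There are
$O(x/\sqrt{y})$ positive integers up to $x+1$ divisible by such a power
with $j\ge2$. If $j=1$ then $p+1=u\ell$ with $u\le2(\log x)^2$. For each
$u$ in this range, the standard upper bound sieve for pairs of primes
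(e.g.\ \cite[Theorem 3.12]{HR}) shows that there are
$O\bigl(x/(\varphi(u)(\log x)^2)\bigr)$ primes $\ell\le(x+1)/u$ with
$u\ell-1$ prime. The sum over $u$ is $O(x\log\log x/(\log x)^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:super}]
Let $3\rho$ be the density of $\mathcal{P}_m$, and put
$x=\rho^{-1}\log X$ and $y=x/(\log x)^2$. Let $\Sigma$ be the set of
$p\in\mathcal{P}_m\cap(x/2,x]$ for which $p+1$ divides $\cL(y)$. By
Lemma~\ref{lem:shift},
$\sum_{p\in\Sigma}\log p=(3/2+o(1))\rho x$. For large $X$ we may therefore
take $\Pi$ as in Lemma~\ref{lem:choose}. Put $D=m\cdot\cL(y)^h$. By
\eqref{eqn:cheb},
\begin{equation}\label{eqn:Dsmall}
\log D=O\bigl(\log X/(\log\log X)^2\bigr)=o(\#\Pi).
\end{equation}
For large $X$ and $p\in\Pi$ we have
$\#A(\F_p)\le(\sqrt{p}+1)^{2g}\le2p^g$. We now estimate the factor
\[
w_p=\frac{\theta_p\cdot\#A(\F_p)}{\gcd(D,\#A(\F_p))}
\]
of Lemma~\ref{lem:sieve} by means of Lemma~\ref{lem:divisor}.

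In case (i), take $m=3$. Then $w_p\le2p^{g-c-h}=2p^{k-h}$, and so
$\sigma(X)\le X^{k-h+o(1)}$ by Lemmas~\ref{lem:sieve}
and~\ref{lem:choose} and \eqref{eqn:Dsmall}.

In case (ii) we have $g>k=h$, so $m(p+1)^h$ divides both $D$ and
$\#A(\F_p)$. Hence $w_p\le2/m$, and
\[
\sigma(X)\ll\exp\left(-\bigl(\log(m/2)+o(1)\bigr)
\frac{\log X}{\log\log X}\right).
\]
It suffices to choose $m$ with $\log(m/2)>\gamma$.

In case (iii), take $m=3$. Here $g=h$, so $\#A(\F_p)$ divides $D$ and
$w_p=\theta_p=1/2+o(1)$. The bound for $\tau(X)$ follows in the same way.
\end{proof}

\section{Proof of Theorem~\ref{thm:two}}\label{sec:two}
In this section $0<\eta<1/10$ is fixed, and implied constants depend at
most on $\eta$ and $e_1$. Let $\kappa$ be as in Theorem~\ref{thm:LPP}. For
a large real number $z$ put
\[
D=\cL\bigl(128\kappa^{-3}\sqrt{z}\,\bigr)^4,
\qquad\text{so that}\qquad \log D\ll\sqrt{z}.
\]
Let $f=x^5+a_2x^3+a_3x^2+a_4x+a_5$. We call a prime $p\in(z/2,z]$
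\textbf{useful for $f$} if $p\nmid\Delta(f)$ and $\#J_f(\F_p)$ divides
$D$. This depends only on $f$ modulo $p$.

\begin{lem}\label{lem:useful}
If $z$ is sufficiently large, then each prime $p\in(z/2,z]$ is useful for
at least $p^{4-\eta}$ of the $p^4$ classes $(a_2,\dots,a_5)$ modulo $p$.
\end{lem}
\begin{proof}
Let $S$ be the set of odd divisors of $D$ in the interval of
Theorem~\ref{thm:LPP}. Choose odd integers $n_1$, $n_2$, $n_3$ in
$[\kappa\sqrt{p}/4,\,\kappa\sqrt{p}/2]$; there are $\gg p^{3/2}$ choices.
Since $n_1n_2n_3\le\kappa p^{3/2}/8$, there is an odd integer $n_4$ for
which $n_1n_2n_3n_4$ lies in that interval. Moreover
$n_4\le2p^2/(n_1n_2n_3)\le128\kappa^{-3}\sqrt{p}$. Thus $n_1n_2n_3n_4$
divides $D$, and belongs to $S$. By the divisor bound each element of $S$
arises from $O(p^{\eta/2})$ triples, and so $\#S\gg p^{3/2-\eta/2}$.

By Theorem~\ref{thm:LPP} there are $\gg p^{6-\eta/2}/(\log p)^3$
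squarefree quintics over $\F_p$ whose Jacobian has order in $S$. Given a
quintic $q$ with leading coefficient $a$, replace it by the monic
polynomial $a^4q(x/a)$, and then translate $x$ to remove the term in
$x^4$. This does not change the curve up to $\F_p$-isomorphism, and each
resulting polynomial arises from $p(p-1)$ quintics. The lemma follows.
\end{proof}

\begin{lem}\label{lem:many}
Let $z$ be sufficiently large and $H\ge e^{2z}$. The proportion of
$f\in\cF(H)$ having fewer than $z^{1-2\eta}/2$ useful primes is
$\ll\exp(-z^{1-2\eta}/8)$.
\end{lem}
\begin{proof}
Let $Q$ be the product of the primes in $(z/2,z]$. By \eqref{eqn:cheb},
$Q\le H$. Choose $(a_2,\dots,a_5)$ uniformly at random modulo $Q$. The
events that the various $p$ are useful are independent. By
Lemma~\ref{lem:useful} and the Prime Number Theorem, the expected number
$\mu$ of useful primes is at least $z^{1-2\eta}$. By Chernoff's
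inequality the probability of having fewer than $\mu/2$ is at most
$e^{-\mu/8}$. Each class modulo $Q$ contains $O(H^{14}/Q^4)$ elements of
$\cF(H)$, while $\#\cF(H)\gg H^{14}$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
We may suppose that $T$ is large. Put $z=\frac12\log T$ and
$R=z^{1/2-3\eta}$. We discard those $f\in\cF(H)$ with
$\rank J_f(\Q)>R$, and those with fewer than $z^{1-2\eta}/2$ useful
primes. By Theorem~\ref{thm:BG} and Lemma~\ref{lem:many}, the proportion
discarded is $O(2^{-R})$.

Let $f$ be one of the remaining polynomials, and let $\Pi$ be its set of
useful primes. These are good for $J_f\subset\PP^{15}$, and their product
is at most $e^{2z}\le X$. The torsion subgroup of an abelian surface over
$\Q$ needs at most four generators, so $J_f(\Q)$ needs at most $R+4$. For
both $Z_{f,F}$ and $W_{f,F}$ we have $\theta_p\le2/3$. The constant in
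Lemma~\ref{lem:sieve} does not depend on the abelian variety, so the
proportion of $F\in\Lambda(X)$ giving a survivor is
\[
\ll D^{R+4}(2/3)^{\#\Pi}\le
\exp\left(O(z^{1-3\eta})-\tfrac12\log(3/2)\,z^{1-2\eta}\right)\ll2^{-R},
\]
uniformly in $f$. Hence the proportion of pairs $(f,F)$ giving a survivor
is $O(2^{-R})$. The theorem follows on taking $\eta<\eps/3$.
\end{proof}

\section{Proof of Theorem~\ref{thm:BM}}
Let $Y\subset A\times\mathbb{A}^t$ be the variety of pairs $(P,F)$ with
$P\in Z_F$, and let $\pi:Y\to\mathbb{A}^t$ be the projection. As a vector
bundle over $A$, the variety $Y$ is smooth, and it has a $K$-point.

\subsection{Proof of (i)}
In Sections~\ref{sec:ell} and~\ref{sec:super} we constructed, for each
large $X$, a single set $\Pi$ which is survived by a proportion $o(1)$ of
the $Z_F$ with $F\in\Lambda(X)$. Its primes have norms in $(x/2,x]$, where
$x$ is a constant multiple of $\log X$.

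The generic fibre of $\pi$ is a smooth geometrically integral curve. By
spreading out, there is a non-zero polynomial $G$ on $\Lambda$ with
coefficients in $\OO_K$ such that, for good $\fp\nmid G(F)$, the equations
$F_i=0$ cut out a smooth model of $Z_F$ at $\fp$. For $\fp\in\Pi$ the
proportion of $F\in\Lambda(X)$ with $\fp\mid G(F)$ is $O(1/\Nm\fp)$, and
$\sum_{\fp\in\Pi}1/\Nm\fp\ll1/\log x$. So for $100\%$ of $F$ the curve
$C=Z_F$ has good reduction at all primes of $\Pi$, and does not survive
$\Pi$.

Suppose that $j:C\to J$ is an embedding as in Conjecture~\ref{conj:P}. By
the Albanese property, the inclusion of $C$ in $A$ has the form
$P\mapsto\alpha(j(P))+P_0$, where $\alpha:J\to A$ is a homomorphism over
$K$ and $P_0\in A(K)$. This identity extends to the smooth models at the
primes of $\Pi$. If some $P_1\in J(K)$ reduced into $j(C(\F_\fp))$ for all
$\fp\in\Pi$, then $\alpha(P_1)+P_0$ would show that $Z_F$ survives $\Pi$.
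Thus the two images in Conjecture~\ref{conj:P} are disjoint.

\subsection{Proof of (ii)}
Suppose $(P_v)\in Z_F(\Ad_K)^{\Br}$. By functoriality it belongs to
$A(\Ad_K)^{\Br}$. Let $\Pi$ be any finite set of good primes. By
Theorem~\ref{thm:dual} there is some $P\in A(K)$ having the same reduction
as $P_\fp$ for each $\fp\in\Pi$. Hence $Z_F$ is a survivor, and (ii)
follows since $\sigma(X)\to0$. The same argument applies to $W_F$, and to
the varieties of Theorem~\ref{thm:two} whenever $\Sha(J_f/\Q)$ is finite.

\subsection{Proof of (iii)}
For $e\ge3$ and $s\ge2$ the codimension in Theorem~\ref{thm:ben} is at
least $2$. Complete intersections in $A$ are Cohen--Macaulay, so we may
apply that theorem to $F_1,\dots,F_c$ in turn. We find that $Z_F$ is
geometrically integral of dimension $k$ for all $F$ outside a subset of
$\mathbb{A}^t$ of codimension at least $2$.

For an archimedean place $v$, let $\Theta_v\subset K_v^t$ be the set of
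$F$ for which the hypersurfaces $F_i=0$ and $A$ meet transversally at some
$K_v$-point. This set is stable under positive scalars. It is open by the
Implicit Function Theorem. It is non-empty, because we can choose forms
vanishing at the origin of $A$ with independent differentials on the
tangent space there. Thus $\prod_v\Theta_v$ is a semi-cone contained in
$\pi(Y(K\otimes\mathbb{R}))$. Choose a small ball $\Psi$ in this
semi-cone, all of whose points have coordinates of absolute value at most
$1$. Then $\OO_K^t\cap X\Psi$ is contained in $\Lambda(X)$ and makes up a
positive proportion of it. By Theorem~\ref{thm:BBL}, a positive lower
proportion of the $Z_F$ are everywhere locally soluble. The remaining
assertions follow from $\sigma(X)\to0$ and from (ii). \qed

\begin{thebibliography}{99}

\bibitem{AHL} Zs.\ \'Ad\'am, L.\ Hajdu and F.\ Luca,
\emph{Representing integers as linear combinations of $S$-units},
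Acta Arith.\ \textbf{138} (2009), 101--107.

\bibitem{AFP} S.\ Asif, F.\ Fit\'e and D.\ Pentland,
\emph{Computing $L$-polynomials of Picard curves from Cartier--Manin
matrices}, Math.\ Comp.\ \textbf{91} (2022), 943--971.

\bibitem{Benoist} O.\ Benoist,
\emph{Le th\'eor\`eme de Bertini en famille},
Bull.\ Soc.\ Math.\ France \textbf{139} (2011), 555--569; arXiv:0911.1118.

\bibitem{Bh} M.\ Bhargava,
\emph{Most hyperelliptic curves over $\Q$ have no rational points},
arXiv:1308.0395.

\bibitem{BG} M.\ Bhargava and B.\ H.\ Gross,
\emph{The average size of the $2$-Selmer group of Jacobians of
hyperelliptic curves having a rational Weierstrass point}, in Automorphic
representations and $L$-functions, Tata Inst.\ Fund.\ Res., 2013, 23--91.

\bibitem{BBL} M.\ Bright, T.\ D.\ Browning and D.\ Loughran,
\emph{Failures of weak approximation in families},
Compos.\ Math.\ \textbf{152} (2016), 1435--1475; arXiv:1506.01817.

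\bibitem{BS} N.\ Bruin and M.\ Stoll,
\emph{The Mordell--Weil sieve: proving non-existence of rational points on
curves}, LMS J.\ Comput.\ Math.\ \textbf{13} (2010), 272--306.

\bibitem{CVV} B.\ Creutz, B.\ Viray and J.\ F.\ Voloch,
\emph{The $d$-primary Brauer--Manin obstruction for curves},
Res.\ Number Theory \textbf{4} (2018); arXiv:1711.00569.

\bibitem{Flynn} E.\ V.\ Flynn,
\emph{The Hasse principle and the Brauer--Manin obstruction for curves},
Manuscripta Math.\ \textbf{115} (2004), 437--466.

\bibitem{FS} N.\ Freitas and S.\ Siksek,
\emph{The asymptotic Fermat's Last Theorem for five-sixths of real
quadratic fields}, Compos.\ Math.\ \textbf{151} (2015), 1395--1415.

\bibitem{HR} H.\ Halberstam and H.-E.\ Richert,
\emph{Sieve Methods}, Academic Press, 1974.

\bibitem{LPP} H.\ W.\ Lenstra, Jr., J.\ Pila and C.\ Pomerance,
\emph{A hyperelliptic smoothness test, II},
Proc.\ London Math.\ Soc.\ \textbf{84} (2002), 105--146.

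\bibitem{OAI} OpenAI,
\emph{Vojta's conjecture and strong Bombieri--Lang},
preprint, 11 December 2026.

\bibitem{Poonen} B.\ Poonen,
\emph{Heuristics for the Brauer--Manin obstruction for curves},
Experiment.\ Math.\ \textbf{15} (2006), 415--420; arXiv:math/0507329.

\bibitem{PV} B.\ Poonen and J.\ F.\ Voloch,
\emph{The Brauer--Manin obstruction for subvarieties of abelian varieties
over function fields}, Ann.\ of Math.\ \textbf{171} (2010), 511--532.

\bibitem{Sch} V.\ Scharaschkin,
\emph{Local-global problems and the Brauer--Manin obstruction},
Ph.D.\ thesis, University of Michigan, 1999.

\bibitem{Serre} J.-P.\ Serre,
\emph{Propri\'et\'es galoisiennes des points d'ordre fini des courbes
elliptiques}, Invent.\ Math.\ \textbf{15} (1972), 259--331.

\bibitem{Stoll} M.\ Stoll,
\emph{Finite descent obstructions and rational points on curves},
Algebra Number Theory \textbf{1} (2007), 349--391.

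\bibitem{Wang} L.\ Wang,
\emph{Brauer--Manin obstruction to weak approximation on abelian
varieties}, Israel J.\ Math.\ \textbf{94} (1996), 189--200.

\bibitem{Z00} Yu.\ G.\ Zarhin,
\emph{Hyperelliptic Jacobians without complex multiplication},
Math.\ Res.\ Lett.\ \textbf{7} (2000), 123--132.

\bibitem{Z04} Yu.\ G.\ Zarhin,
\emph{The endomorphism rings of Jacobians of cyclic covers of the
projective line}, Math.\ Proc.\ Cambridge Philos.\ Soc.\ \textbf{136}
(2004), 257--267.

\end{thebibliography}

\end{document}
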